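\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Edge-following entanglement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every many-body state which reduces to a Chern insulator away from the material boundary has entanglement entropy at least $(\frac{|k|}{6}-o(1))\log L$, on average over the boundary intervals in any stretch of length $L$. Here $k$ is the Chern number. No Hamiltonian, symmetry or conformal invariance is assumed at the boundary, and free edges attain the bound. The result also holds for chiral superconductors, for interacting bulks in the same phase, and around corners and bumps. It comes from a speed limit for modular flows.
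\end{abstract}

\section{Introduction}
{\bf Physical motivation.} The boundary of a Chern insulator can be bent or roughened without destroying its chiral states. For independent electrons this is a theorem. Thiang \cite{Thiang} used the $K$-theory of quarter-plane algebras to show that the gap-filling states and their quantised current survive corners and imperfections. The current has since been computed for much more general boundaries \cite{LT,DZ}, and the edge spectrum is known to have an absolutely continuous part \cite{BW,DSZ,BY}. These results concern a one-particle Hamiltonian. Once the electrons interact near the boundary there are no one-particle states to count, and another measure of the edge is needed.

The usual measure is the central charge. If the edge is a conformal field theory with central charges $c_L,c_R$, an interval of length $L$ has entanglement entropy $\frac16(c_L+c_R)\log L$ \cite{CC,ES}. The bulk is believed to fix the difference $c_-=c_L-c_R$ \cite{Kitaev}. One therefore expects that no treatment of the boundary can bring the coefficient of $\log L$ below $|c_-|/6$. However, an interacting and disordered lattice edge has no reason to be conformal, and so this argument does not apply to it.

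{\bf Main result.} We prove the expected inequality for arbitrary edges. Let the bulk be a gapped free-fermion system with Chern number $\nu$ in the Majorana convention. Thus $c_-=\nu/2$, and a Chern insulator of Chern number $k$ has $\nu=2k$. An \emph{edge state} is any even state $\psi$ on the half-plane $\HH=\ZZ\times\NN$ whose two-point function converges rapidly to that of the bulk (Definition \ref{def:edge}). For finite sets $X\subset X^+$ put
\begin{equation}\label{eq:M}
M_\psi(X,X^+)=S_\psi(X)+S_\psi(X^+)-S_\psi(X^+\setminus X),
\end{equation}
where $S_\psi$ is the von Neumann entropy. For pure $\psi$ this is the mutual information between $X$ and everything outside $X^+$. Half of it is the standard regularised entanglement entropy \cite{CHMY}, in which a wide collar $X^+\setminus X$ removes the area term of the bulk. Write $X^{+r}$ for the set of sites within $\ell^\infty$-distance $r$ of $X$. For the stretch of boundary $[x_0,x_0+L]$, define
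\[
\cE_r(L)=\tfrac12\operatorname*{mean}_{x_0\le a<b\le x_0+L}M_\psi(X_{ab},X_{ab}^{+r}),\qquad X_{ab}=[a,b)\times[0,L),
\]
the mean being over pairs of integers.

\begin{theorem}\label{thm:main}
Let $\psi$ be an edge state of a bulk with Chern number $\nu$, and let $r\le L^{o(1)}$. Then, uniformly in $x_0$,
\[
\cE_r(L)\ \ge\ \Big(\frac{|\nu|}{12}-o(1)\Big)\log L\qquad(L\to\infty).
\]
If $\psi$ is a ground state of a finite-range Hamiltonian, with arbitrary interactions in a strip along the boundary, and $r\le(\log L)^{21}$, then $\cE_r(L)\ge\frac{|\nu|}{12}\log L-O(\log\log L)$.
\end{theorem}

For every even $\nu$ there is a free edge attaining the coefficient (Proposition \ref{prop:sharp}). The state $\psi$ need not be pure, homogeneous, or invariant under any symmetry besides fermion parity. The bound holds on every long stretch, including stretches that turn a corner, and it extends to interacting bulks in the phase of a free one. It does not cover fractional phases.

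{\bf Mathematical approach and previous work.} Rigorous results on interacting chiral edges include the computation of transport coefficients at weak coupling \cite{AMP,MP}. For the bulk, Sopenko \cite{Sopenko} showed that $\nu$ modulo $48$ is an invariant of interacting phases. The idea that $c_-\neq0$ obstructs a tensor factorisation of the edge appears in \cite{HOW}, and entropic definitions of the total central charge, with their relation to gapped boundaries, are developed in \cite{KLLMS,LLAM} under axioms on the state. We know of no earlier proof of a lower bound on the entanglement of a general edge that grows with $L$.

We use the modular flow $\rho^{it}$ of a reduced density matrix. It was argued in \cite{KSKA,ZSSLK,Fan} that in a chiral phase this flow changes entropies at the rate $\pi c_-/3$. The closest antecedent of our proof is \cite{LLMS}, where that rate is used to show that chirality is incompatible with an exact area law. Those arguments assume conformal invariance or exact entropy identities, and the rate can have spurious values in general states \cite{GL}.

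Our proof has two parts. First, we cut out a strip along the edge in such a way that its true modular flow can be identified near the cut, however complicated the edge is. The flow pumps entropy at the predicted rate. Second, we show that the pumped entropy is bounded by the entanglement of the edge until modular time $\frac1{2\pi}\log(1/I)$, where $I$ is a conditional mutual information between the two ends of the interval. Strong subadditivity makes $I$ of order $L^{-2}$ on average, up to smaller factors, unless the entanglement is already large. Multiplying the rate by the time gives $M\gtrsim\frac{|c_-|}3\log L$.

{\bf Outline.} Section \ref{sec:recap} fixes the setting. Section \ref{sec:speed} proves the speed limit, which holds for any finite quantum system. Section \ref{sec:pump} constructs the entropy pump, and Section \ref{sec:proof} proves Theorem \ref{thm:main}. Corners, interacting bulks and sharpness are treated in Section \ref{sec:general}.

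\section{Recap: Chern insulators and their edges in many-body language}\label{sec:recap}

\subsection{Abstract Chern insulator}
Each site of $\ZZ^2$ carries the same even number of Majorana operators $\gamma_j=\gamma_j^*$, with $\{\gamma_i,\gamma_j\}=2\delta_{ij}$. The mode $j$ has position $(x_j,y_j)$ and basis vector $e_j$. We write $\gamma(f)=\sum_jf_j\gamma_j$, so that $\gamma(f)^*=\gamma(\bar f)$, and $\cA(X)$ for the algebra generated by the modes in $X$. All states are even.

The \emph{covariance} $\Gamma_\varphi$ of a state is defined by $\varphi(\gamma(f)^*\gamma(f'))=\langle f,(1+\Gamma_\varphi)f'\rangle$. It is a self-adjoint, purely imaginary contraction. Every such operator is the covariance of a unique quasi-free state, which is pure when the square of the covariance is $1$. A real orthogonal operator $V$ induces an automorphism that changes covariances by $\Gamma_\varphi\mapsto V\Gamma_\varphi V^*$.

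The bulk is given by a bounded, self-adjoint, purely imaginary operator $h$ of finite range, with no spectrum in $(-g,g)$. Periodicity is not assumed. The Hamiltonian $\frac14\sum h_{ij}\gamma_i\gamma_j$ has the quasi-free ground state $\omega$ with covariance $\Gamma=\operatorname{sgn}h$. We denote by $\nu$ the Chern number of the projection $P_-=\frac12(1-\Gamma)$, and by $\bar\omega$ the quasi-free state with covariance $-\Gamma$.

The only topological input is the one-particle bulk-edge correspondence \cite{EG}, \cite[Theorem 1]{DZ}. Let $\hat h$ be the compression of $h$ to a half-plane $\{y<y_1\}$ and let $\xi$ be the indicator of $\{x<x_1\}$. Then
\begin{equation}\label{eq:bec}
\Tr\big(i[\hat h,\xi]\,\phi(\hat h)\big)=\pm\frac{\nu}{2\pi}\int\phi(u)\,du,\qquad\phi\in C_c^\infty((-g,g)),
\end{equation}
with a sign fixed by orientation conventions.

We also use a standard fact, referred to below as \emph{locality}. Let $K$ be self-adjoint with fixed finite range and $\|K\|=O(\beta)$, $\beta\geq1$. Let $\phi$ be analytic and bounded by $\Phi$ on $\{|\operatorname{Re}u|\le\|K\|+1,\ |\operatorname{Im}u|\le1\}$. By Bernstein's theorem, $\phi$ is within $O(\beta\Phi e^{-cm/\beta})$ of a polynomial of degree $m$ on $[-\|K\|,\|K\|]$. Hence the entries of $\phi(K)$ at distance $d$ are $O(\beta\Phi e^{-cd/\beta})$. The same bound controls the change in a row of $\phi(K)$ when $K$ is altered at distance $d$ from it. The entries of $\Gamma$ also decay exponentially, because of the gap.

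\subsection{Edge states}
\begin{definition}\label{def:edge}
An even state $\psi$ of $\cA(\HH)$ is an \emph{edge state} of $\omega$ if
\[
\varepsilon_\psi(y):=\sup\{|(\Gamma_\psi-\Gamma)_{ij}|:\ y_i,y_j\ge y\}
\]
decays faster than every power of $y$.
\end{definition}

\begin{lemma}\label{lem:ground}
Let $H$ be a bounded, even, finite-range interaction on $\HH$, with $[H,\gamma_j]=\gamma(he_j)$ whenever $y_j$ exceeds some constant. Every even ground state $\psi$ of $H$ is an edge state, and $\varepsilon_\psi(y)=O(e^{-cy})$.
\end{lemma}
\begin{proof}
Let $\Psi$ be the GNS vector and $\mathsf H\ge0$ the GNS Hamiltonian. Take $j$ at large height $y$, and let $f$ be $P_-e_j$ cut off at distance $y/2$ from $j$. Then $\|f-P_-e_j\|=O(e^{-cy})$. For integers $m\le c'y$,
\[
(\mathsf H+\|h\|)^m\gamma(f)\Psi=\gamma\big((h+\|h\|)^mf\big)\Psi .
\]
The left side has norm at least $\|h\|^m\|\gamma(f)\Psi\|$. The right side has norm $O\big((\|h\|-g)^m+(2\|h\|)^me^{-cy}\big)$. Taking $m$ to be a small multiple of $y$ shows that $\gamma(f)\Psi$ is exponentially small. Since $\gamma_j=\gamma(f)+\gamma(f)^*$ up to an exponentially small error, the anticommutation relations now give the two-point function.
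\end{proof}

\subsection{Entropies}
We write $S(Z|X)=S(ZX)-S(X)$ and $I(Z:Y|X)=S(Z|X)-S(Z|XY)$, where juxtaposition means disjoint union. Given an ordered list of disjoint finite sets, the Jordan--Wigner transformation turns their algebra into a tensor product. For an even state it preserves the density matrix of every union of consecutive sets. The following facts therefore hold for fermions.
\begin{itemize}
\item[(E1)] $I(Z:Y|X)\ge0$ (strong subadditivity), and $S(Z|X)+S(Z|Y)\ge0$ (weak monotonicity).
\item[(E2)] If $\frac12\|\rho-\rho'\|_1\le\theta$ on $ZX$, then $S(Z|X)$ differs in the two states by at most $2\theta\log d_Z+2\log2$, where $d_Z$ is the Hilbert space dimension of $Z$. The term $2\log2$ may be replaced by $O(\sqrt\theta)$ \cite{Winter}.
\item[(E3)] Among states with a given covariance, the quasi-free one maximises $S(Z|X)$ (cf.\ \cite{WGC}). Indeed, the relative entropy of a state with respect to its quasi-free counterpart is the difference of their entropies, and it decreases on restriction from $ZX$ to $X$.
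\end{itemize}
By (E1), $M(X,X^+)$ lies between $0$ and $2S(X)$. It increases with $X$ and decreases with $X^+$.

The quasi-free state with covariance $\cG$ has entropy $S_\cG(X)=\frac12\Tr h_2\big(\frac{1-|1_X\cG1_X|}2\big)$, where $h_2$ is the binary entropy and the trace is over the modes in $X$. By Weyl's inequality, this changes by $O(|X|\sqrt\delta)$ if $\cG$ changes by $\delta$ in norm. Suppose that $\cG^2=1$, and put $D=1_{X^c}\cG1_X$. Then $1_X-(1_X\cG1_X)^2=D^*D$ and $T_X:=-[\cG,1_X]^2=D^*D\oplus DD^*$. Consequently
\begin{equation}\label{eq:F}
S_\cG(X)=\tfrac12\Tr F(T_X),\qquad F(z)=\tfrac12h_2\Big(\frac{1-\sqrt{1-z}}2\Big).
\end{equation}
The function $F$ is smooth on $(0,1]$, and we extend it smoothly to $(0,2]$. It satisfies $F(0)=0$, $F''(z)=O(1/z)$, and
\begin{equation}\label{eq:integral}
\int_{-\infty}^\infty F\big(\sech^2\tfrac u2\big)\,du=\frac12\int_{-\infty}^\infty h_2\Big(\frac1{1+e^u}\Big)\,du=\frac{\pi^2}6 .
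\end{equation}

\section{A speed limit for modular flow}\label{sec:speed}
In this section $A,B,C,E$ are arbitrary finite-dimensional systems. If $I(A:C|B)=0$, the modular flows of $AB$ and $ABC$ differ by a unitary on $BC$. We first estimate how long this remains approximately true. The resolvent method is that of \cite{CV,GW}, and the exponential rate is familiar from the modular chaos bound \cite{dBL}.

\begin{lemma}\label{lem:chaos}
Let $\rho_{ABC}$ be faithful and $I=I(A:C|B)$. For real $t$ and $0<\eta\le1$,
\[
\big\|\big(\rho_{AB}^{it}\rho_{ABC}^{-it}-\rho_B^{it}\rho_{BC}^{-it}\big)\rho_{ABC}^{1/2}\big\|_2\ \le\ \theta:=e^{\pi|t|}\Big(\sqrt{I\log(d_C/\eta)}+\sqrt\eta\Big).
\]
\end{lemma}
\begin{proof}
On the Hilbert--Schmidt spaces of $ABC$ and $BC$, respectively, put
\[
\Delta\cO=\rho_{AB}\cO\rho_{ABC}^{-1},\quad\zeta=\rho_{ABC}^{1/2},\qquad\Delta_0\cO=\rho_B\cO\rho_{BC}^{-1},\quad\zeta_0=\rho_{BC}^{1/2}.
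\]
The isometry $\iota:\cO\zeta_0\mapsto\cO\zeta$ satisfies $\iota^*\Delta\iota=\Delta_0$. Let
\[
w_s=(s+\Delta)^{-1}\zeta-\iota(s+\Delta_0)^{-1}\zeta_0 .
\]
Expanding gives $\langle w_s,(s+\Delta)w_s\rangle=\langle\zeta,(s+\Delta)^{-1}\zeta\rangle-\langle\zeta_0,(s+\Delta_0)^{-1}\zeta_0\rangle$. Therefore
\[
\int_0^\infty s\|w_s\|^2\,ds\le\langle\zeta_0,\log\Delta_0\,\zeta_0\rangle-\langle\zeta,\log\Delta\,\zeta\rangle=I .
\]
The vector to be estimated is
\[
\Delta^{it}\zeta-\iota\Delta_0^{it}\zeta_0=-\frac{\sin(\pi it)}\pi\int_0^\infty s^{it}w_s\,ds .
\]
This formula is the usual one for fractional powers, continued to imaginary exponents using $w_s=O(s^{-2})$.

Put $\Lambda=d_C/\eta$. By Cauchy--Schwarz, the integral over $[1/\Lambda,\Lambda]$ has norm at most $\sqrt{2I\log\Lambda}$. For the tails, note that $\|\Delta^{\pm1/2}\zeta\|^2\le d_C$, because $\Tr(\rho_{AB}\otimes1_C)=d_C$ and $\rho_{ABC}\le d_C\,\rho_{AB}\otimes1_C$. The same holds for $\Delta_0$. The inequalities $(s+\lambda)^{-1}\le\frac12(s\lambda)^{-1/2}$ and $|(s+\lambda)^{-1}-s^{-1}|\le\frac12\lambda^{1/2}s^{-3/2}$ then give
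\[
\|w_s\|\le\sqrt{d_C}\,\min(s^{-1/2},s^{-3/2}).
\]
The two tails contribute at most $4\sqrt\eta$. Finally, $|\sin(\pi it)|\le\frac12e^{\pi|t|}$.
\end{proof}

\begin{proposition}\label{prop:speed}
Let $\rho$ be a state on $EABC$ with $\rho_{ABC}$ faithful, and let $\rho(t)=\rho_{ABC}^{it}\,\rho\,\rho_{ABC}^{-it}$. With $\theta$ as above,
\[
S_{\rho(t)}(E|A)-S_\rho(E|A)\ \le\ S_\rho(B|C)+S_\rho(B|AE)+4\theta\log d_A+3 .
\]
\end{proposition}
\begin{proof}
Let $\rho'=\rho_{AB}^{it}\rho\rho_{AB}^{-it}$, and $\rho''=u\rho(t)u^*$ with $u=\rho_B^{it}\rho_{BC}^{-it}$. The marginal of $\rho(t)$ on $ABC$ is $\rho_{ABC}$. Applying Lemma \ref{lem:chaos} to a purification of $\rho(t)$ gives $\frac12\|\rho'-\rho''\|_1\le\theta$. Since $u$ acts on $BC$,
\[
S_{\rho''}(A|BC)=S_\rho(A|BC),\qquad S_{\rho''}(A|E)=S_{\rho(t)}(A|E).
\]
The entropies of $C$, $E$, $ABC$ and $ABE$ are the same in $\rho'$ as in $\rho$. Write $S(BC)=S(ABC)-S(A|BC)$ and $S(AE)=S(E)+S(A|E)$. By (E2), up to an error $2\theta\log d_A+2\log2$ in each case, $S_{\rho'}(BC)$ equals $S_\rho(BC)$ and $S_{\rho'}(AE)$ equals $S_{\rho(t)}(AE)$. Insert these into weak monotonicity for $\rho'$,
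\[
S_{\rho'}(BC)-S_{\rho'}(C)+S_{\rho'}(ABE)-S_{\rho'}(AE)\ge0,
\]
and use $S_{\rho(t)}(A)=S_\rho(A)$.
\end{proof}

\section{Entropy transport along a softened cut}\label{sec:pump}
We now construct a state to which Proposition \ref{prop:speed} applies, and in which its left side can be computed.

\subsection{Scales}
Fix an edge state $\psi$. Let $L\to\infty$, with integers $\ell_0=\ell_0(L)$ and $\ell$ such that
\begin{equation}\label{eq:scales}
\ell_0\ge(\log L)^3,\qquad\ell=\ell_0^7\le\sqrt L,\qquad\varepsilon_\psi(\ell)=O(L^{-\infty}).
\end{equation}
Put $\beta=\beta_0\log L$, where $\beta_0$ is a large constant. Times always satisfy $|t|\le\log L$.

We distinguish two sizes of error. A \emph{negligible} quantity is $O(L^{-m})$ for every $m$. It stays negligible when multiplied by $e^{O(\beta)}$. A \emph{small} quantity is $O(L^{-m})$ with $m$ as large as we wish once $\beta_0$ is large. The basic example is $e^{-\beta g/2}$. Small quantities will only be subjected to square roots and to multiplication by fixed powers of $L$, finitely many times, so one choice of $\beta_0$ makes all of them $o(1)$. All estimates are uniform in $t$ and in horizontal positions.

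\subsection{The softened strip}
Let $\hat h$ be the compression of $h$ to $\{y<5\ell\}$, extended by zero, and let $K=\beta\hat h$. Add a second layer of fermions on $\ZZ^2$, with Pauli matrices acting on the layer index. For a self-adjoint, purely imaginary $\vartheta$, the operator $R(\vartheta)=\exp(-\frac i2\vartheta\otimes\sigma_x)$ is real orthogonal, and it takes the covariance $1\otimes\sigma_y$ to $\sin\vartheta\otimes\sigma_z+\cos\vartheta\otimes\sigma_y$. For $\vartheta=\frac\pi2\Gamma$ the result is $\Gamma\otimes\sigma_z$, the covariance of $\omega\otimes\bar\omega$. For $\vartheta_K=\arctan\sinh(K/2)$ it is the pure covariance
\begin{equation}\label{eq:G}
G=\tanh(K/2)\otimes\sigma_z+\sech(K/2)\otimes\sigma_y .
\end{equation}
This purifies the Gibbs state of $\hat h$ at inverse temperature $\beta$.

Let $\chi$ be the indicator of $\{y\ge3\ell\}$, and put $V=R(\chi\vartheta_K\chi)R(\frac\pi2\chi\Gamma\chi)^*$. Apply $V$ to $\psi\otimes\bar\omega$, and mix in the tracial state with weight $e^{-L}$. Call the result $\Omega$. The mixing only serves to make all density matrices faithful.

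\begin{lemma}\label{lem:Omega}
On the first layer below height $3\ell$, the state $\Omega$ is negligibly close to $\psi$ in norm. The entries of $\Gamma_\Omega-G$ are small between modes of height at least $\ell$, and negligible between modes of height at least $7\ell/2$.
\end{lemma}
\begin{proof}
The first claim holds because $V$ is the identity below $3\ell$. For the second, let $\tilde V$ be defined like $V$ but without $\chi$. It takes $\Gamma\otimes\sigma_z$ exactly to $G$. By locality, $\vartheta_K$ and $\Gamma$ have range $\ell_0$ up to negligible errors. Truncating the exponential series shows that $V$ and $\tilde V$ have range $O(\ell_0\log^2L)$ in the same sense. So their rows at heights $\ge7\ell/2$ differ negligibly.

Below $9\ell/2$, the rows of $\vartheta_K$ are negligibly close to those of $\arctan\sinh(\beta h/2)$, which is within $O(e^{-\beta g/2})$ of $\frac\pi2\Gamma$. Thus below $4\ell$ the rows of both $V$ and $\tilde V$ differ from those of the identity by a small amount. Finally, $\Gamma_\psi$ may be replaced by $\Gamma$ at heights $\ge\ell$, by \eqref{eq:scales}.
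\end{proof}

The sites at height $\ge5\ell$ decouple in $G$, and we discard them in both layers. We then \emph{unfold}, moving the second-layer site $(x,y)$ to $(x,10\ell-1-y)$. Now $G$ is a pure covariance on a single copy of $\ZZ^2$. The first layer lies below the line $y=5\ell$ and the second lies above it. We call this line the \emph{seam}. Define
\begin{equation}\label{eq:Gt}
G_t=(e^{-itK}\oplus1)\,G\,(e^{itK}\oplus1)=(1\oplus e^{itK})\,G\,(1\oplus e^{-itK}).
\end{equation}
Its diagonal blocks do not depend on $t$. Its off-diagonal blocks are multiples of $e^{\mp itK}\sech(K/2)$. By locality and the bulk gap, these are small except within $\ell_0/4$ of the seam. Hence, in the unfolded plane, $G_t$ differs by an operator of small norm from its truncation to range $\ell_0$.

For integers $a,b$ with $\ell\le b-a\le L$, define the regions of Fig.\ \ref{fig:strip}:
\begin{align*}
A&=[a-4\ell,a)\times[0,5\ell),&B&=[a,b)\times[0,5\ell),\\
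C&=[b,b+4\ell)\times[0,5\ell),&E&=[a-2\ell,b+2\ell)\times[5\ell,6\ell).
\end{align*}

\begin{figure}
\centering
\begin{tikzpicture}[scale=0.36]
\fill[lightgray,opacity=0.3] (-6,0) rectangle (22,2);
\draw[ultra thick] (-6,0)--(22,0);
\draw[dashed] (-6,5)--(22,5);
\draw (-4,0) rectangle (0,5); \draw (0,0) rectangle (16,5); \draw (16,0) rectangle (20,5);
\draw (-2,5) rectangle (18,6.2);
\node at (-2,3.3) {$A$}; \node at (8,3.3) {$B$}; \node at (18,3.3) {$C$}; \node at (8,5.6) {$E$};
\node[below] at (0,0) {$a$}; \node[below] at (16,0) {$b$};
\node[right] at (22,5) {seam}; \node[right] at (22,0) {boundary};
\end{tikzpicture}
\caption{The unfolded strip. Nothing is known about the state near the material boundary. Above the shaded zone it is essentially quasi-free.}\label{fig:strip}
\end{figure}

\subsection{Modular flow near the seam}
Let $\rho$ be the density matrix of $\Omega$ on $ABC$, and put $\Omega_t=\Omega(\rho^{-it}\cdot\rho^{it})$. Although $\rho$ depends on the unknown edge, its flow is explicit near the seam.

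\begin{lemma}\label{lem:flow}
On $E^{+\ell}=[a-3\ell,b+3\ell)\times[4\ell,7\ell)$, the covariance of $\Omega_t$ differs from $G_t$ by a small amount.
\end{lemma}
\begin{proof}
The flow preserves the state of $ABC$ and the state of the second layer, so only the entries between the layers need attention. Write $\gamma,\tilde\gamma$ for the fields of the two layers. Let $K'$ be the compression of $K$ to $ABC$. Call a mode of $ABC$ \emph{interior} if it has height at least $15\ell/4$ and is at least $\ell/4$ from the two vertical sides of $ABC$.

The kernel of $1+G$ consists of the vectors $(f,-ie^{K/2}f)$. Let $j$ be interior, and let $f$ be $e_j$ or $e^{-K}e_j$. We cut off all tails at distance $\ell_0$, at negligible cost. By Lemma \ref{lem:Omega}, the operator $\gamma(f)-i\tilde\gamma(e^{K/2}f)$ annihilates the GNS vector of $\Omega$ up to a negligible error. Since $\bar K=-K$, for odd $\cO\in\cA(ABC)$ this gives
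\[
\Omega(\cO\gamma_j)\approx i\Omega\big(\cO\tilde\gamma(e^{K/2}e_j)\big)=-i\Omega\big(\tilde\gamma(e^{K/2}e_j)\cO\big)\approx\Omega\big(\gamma(e^{K'}e_j)\cO\big).
\]
The total error is at most $\epsilon(\|\cO^*\rho^{1/2}\|_2+\|\cO\rho^{1/2}\|_2)$ with $\epsilon$ negligible. So the odd operator $Z_j=\gamma_j\rho-\rho\,\gamma(e^{K'}e_j)$ obeys this bound for $|\Tr(Z_j\cO)|$.

Use an eigenbasis of $\rho$ consisting of vectors of definite parity, with eigenvalues $p_m$. Choosing $\cO_{m'm}=\overline{(Z_j)_{mm'}}/(p_m+p_{m'})$ yields
\[
\|Z_j\|_\rho:=\Big(\sum_{m,m'}\frac{|(Z_j)_{mm'}|^2}{p_m+p_{m'}}\Big)^{1/2}\le\sqrt2\,\epsilon .
\]
For a mode $j$ that is not interior, the same argument gives $\|Z_j\|_\rho=e^{O(\beta)}$.

Now let $l$ be a first-layer mode in $E^{+\ell}$. For $\lambda>0$ put
\[
\phi_\lambda(u)=(1+\lambda)\,\frac{\lambda^{it}-e^{itu}}{\lambda-e^u}.
\]
On $\{|\operatorname{Re}u|\le\|K\|+1,\ |\operatorname{Im}u|\le1\}$ this function is analytic and bounded by $e^{O(\beta)}$, uniformly in $\lambda$. With $\lambda=p_{m'}/p_m$ we have
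\[
(Z_j)_{mm'}=p_m\,\gamma\big((\lambda-e^{K'})e_j\big)_{mm'},\qquad(\rho^{-it}\gamma_l\rho^{it})_{mm'}=\lambda^{it}(\gamma_l)_{mm'} .
\]
It follows that
\[
\big(\rho^{-it}\gamma_l\rho^{it}-\gamma(e^{itK'}e_l)\big)_{mm'}=\sum_j\phi_\lambda(K')_{jl}\,\frac{(Z_j)_{mm'}}{p_m+p_{m'}} .
\]
Multiply by $\sqrt{p_{m'}}\le\sqrt{p_m+p_{m'}}$ and take Hilbert--Schmidt norms:
\[
\big\|\big(\rho^{-it}\gamma_l\rho^{it}-\gamma(e^{itK'}e_l)\big)\rho^{1/2}\big\|_2\le\sum_j\sup_\lambda|\phi_\lambda(K')_{jl}|\,\|Z_j\|_\rho .
\]
For interior $j$ the second factor is negligible. Every other $j$ is at least $\ell/4$ from $l$, so the first factor is negligible by locality. Thus $\Omega_t(\tilde\gamma_{l'}\gamma_l)$ is negligibly close to $\Omega(\tilde\gamma_{l'}\gamma(e^{itK'}e_l))$. We may replace $K'$ by $K$ here, and Lemma \ref{lem:Omega} gives the corresponding entry of $G_t$.
\end{proof}

\subsection{A vertex formula for entropies}
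We will subtract entropies much larger than $\log L$, so we need exact cancellations. Fix a height $L'\in[L/2,2L]$, and draw the lines
\begin{gather*}
x=a-j\ell,\quad x=b+j\ell\quad(0\le j\le5),\\
y=j\ell\quad(0\le j\le7),\qquad y=L',\ L'+4\ell,\ L'+5\ell .
\end{gather*}
The bounded rectangles of this grid are \emph{tiles}, and a \emph{region} is a union of tiles. The lines halfway between consecutive grid lines cut the plane into \emph{cells}, one around each grid vertex $v$. Let $\Pi_v$ be the projection onto the cell of $v$. The \emph{pattern} of a region $X$ at $v$ records which of the four rectangles at $v$ belong to $X$.

Put $n=\ell_0^5$. Replace $F'$ on $[0,n^{-1/2}]$ by its value at $n^{-1/2}$, approximate the result using Jackson's theorem, and integrate. This gives a decomposition on $[0,2]$,
\begin{equation}\label{eq:pq}
F=p+q,\qquad p(0)=q(0)=0,\qquad\|p'\|_\infty=O(\log n),\qquad\|q'\|_{L^1}=O(n^{-1/2}),
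\end{equation}
with $p$ a polynomial of degree $n$. Set $q=0$ on the negative axis. Two self-adjoint matrices whose difference has rank $m$ have eigenvalue counting functions that differ by at most $m$. Hence
\begin{equation}\label{eq:rank}
\text{a perturbation of rank }O(\ell_0^2)\text{ changes }\Tr q(\cdot)\text{ by }O(\ell_0^{-1/2}).
\end{equation}

Let $\cG$ be $\Gamma$ or $G_t$, let $\cG'$ be its truncation to range $\ell_0$, and put $T'_X=-[\cG',1_X]^2$. Define
\begin{equation}\label{eq:sv}
s_v(X)=\tfrac12\Tr\big(\Pi_v\,p(T'_X)\big)+\tfrac12\Tr q\big(\Pi_vT'_X\Pi_v\big).
\end{equation}
The operator $p(T'_X)$ has range $2n\ell_0\ll\ell$, so $s_v(X)$ depends only on $\cG'$ and $X$ near the cell. A small change in $\cG'$ there changes $s_v$ by $o(1)$.

\begin{lemma}\label{lem:vertex}
The number $s_v(X)$ depends on $X$ only through its pattern at $v$. It is the same for complementary patterns, and zero for the empty one. For every region,
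\[
S_\cG(X)=\sum_vs_v(X)+o(1).
\]
\end{lemma}
\begin{proof}
The first claims follow from the preceding remark and $[\cG',1_{X^c}]=-[\cG',1_X]$. The operators $T_X$ and $T_X'$ have rank $O(L^2)$ and a small difference, so we may use $T'_X$ in \eqref{eq:F}. The terms involving $p$ sum exactly to $\frac12\Tr p(T'_X)$.

The operator $T'_X$ has range $2\ell_0$ and is supported within $\ell_0$ of the grid lines. These meet the walls of the cells at a bounded number of points. Therefore $T'_X-\sum_v\Pi_vT'_X\Pi_v$ has rank $O(\ell_0^2)$, and \eqref{eq:rank} handles the terms involving $q$.
\end{proof}

The next lemma transfers this formula to states which are not quasi-free. It uses the two-sided estimate of the entanglement bootstrap \cite{SKK}.

\begin{lemma}\label{lem:sandwich}
Let $Z$ be a region that does not touch the outermost grid lines, and let $U$ be the union of the other tiles sharing a vertex with $Z$. Suppose that the covariance of a state $\varphi$ differs from $\cG$ by a small amount on $ZU$. Then for every region $X$ disjoint from $Z$,
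\[
S_\varphi(Z|X)=\sum_v\big(s_v(ZX)-s_v(X)\big)+o(1).
\]
Only the vertices of tiles of $Z$ contribute.
\end{lemma}
\begin{proof}
By (E1) and (E3),
\[
-S_\cG(Z|U\setminus X)-o(1)\ \le\ S_\varphi(Z|X)\ \le\ S_\cG(Z|U\cap X)+o(1).
\]
Apply Lemma \ref{lem:vertex} to both bounds. Vertices not touching $Z$ drop out. At a vertex touching $Z$, the region $U\cap X$ has the pattern of $X$. Also, $Z\cup(U\setminus X)$ and $U\setminus X$ have the patterns complementary to $X$ and $ZX$ respectively. So both bounds equal the stated sum, up to $o(1)$.
\end{proof}

\subsection{The entropy pump}
\begin{proposition}\label{prop:pump}
With a sign independent of $t$,
\[
S_{\Omega_t}(E|A)-S_\Omega(E|A)=\pm\frac{\pi\nu}6\,t+o(1).
\]
\end{proposition}
\begin{proof}
Write $s_v^t$ for \eqref{eq:sv} with $\cG=G_t$. By Lemmas \ref{lem:flow} and \ref{lem:sandwich},
\begin{equation}\label{eq:EA}
S_{\Omega_t}(E|A)=\sum_{v\text{ touching }E}\big(s^t_v(EA)-s^t_v(A)\big)+o(1).
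\end{equation}
If $v$ is off the seam, $s_v^t$ does not depend on $t$.

Let $v$ be on the seam, and let $Q$ be the tile to its lower right. Put $T=-[G,1_Q]^2$ and $R_t=1\oplus e^{itK}$. Since $R_t$ commutes with $1_Q$, \eqref{eq:Gt} gives $-[G_t,1_Q]^2=R_tTR_t^*$. Up to small errors, the second-layer rows of $T$ are supported within $\ell_0$ of the top side of $Q$. The wall of the cell crosses this side at a single point. So $[\Pi_v,R_t]T$ is, up to a small error, supported within $O(\ell_0)$ of that point. By \eqref{eq:rank}, the $q$-term of $s^t_v(Q)$ is constant up to $o(1)$. The $p$-term changes by
\[
\tfrac12\Tr\big((R_t^*\Pi_vR_t-\Pi_v)\,p(T)\big)+o(1).
\]

This trace is concentrated near the same point. There $\Pi_v$ agrees with the indicator $\xi$ of a left half-plane, and $Q$ agrees with the whole first layer, for which $T$ would equal $\sech^2(K/2)\otimes1$. Let $\phi(u)$ be $p(\sech^2\frac u2)$ times a smooth cutoff that is supported in $(-\beta g,\beta g)$ and equals $1$ on the middle half. The cutoff changes the function by a small amount. The operator $\phi(K)$ is small away from the seam, and decays rapidly with the distance from it because $\phi$ is supported in the bulk gap. So the change is, up to $o(1)$,
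\[
\tfrac12\Tr\big((e^{-itK}\xi e^{itK}-\xi)\,\phi(K)\big)=-\tfrac t2\Tr\big(i[K,\xi]\,\phi(K)\big)=\mp\frac{t\nu}{4\pi}\int\phi ,
\]
by \eqref{eq:bec}. By \eqref{eq:integral} and \eqref{eq:pq}, $\int\phi=\pi^2/6+O(\beta n^{-1/2})$, and $t\beta n^{-1/2}\to0$. Therefore
\[
s_v^t(Q)-s_v^0(Q)=\tau+o(1),\qquad\tau=\mp\frac{\pi\nu t}{24}.
\]

For the lower left tile, $\xi$ is replaced by $1-\xi$, which gives $-\tau$. For the upper tiles we use the other expression in \eqref{eq:Gt}, which reverses $t$. The upper left tile gives $\tau$ and the upper right tile gives $-\tau$. For two tiles on the same side of the seam, the contributions of the two walls cancel.

Now read off \eqref{eq:EA}. Up to complementation, $EA$ has the pattern ``upper left'' at $x=a-2\ell$ and at $x=b+2\ell$, and ``lower right'' at $x=a$. The region $A$ has the pattern ``lower left'' at $x=a$. At all other vertices in the sum the change is $o(1)$. The total is $3\tau-(-\tau)=4\tau$.
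\end{proof}

\section{Edge-following entanglement}\label{sec:proof}

\subsection{A bound for one interval}
For $X=[a,b)\times[0,L')$, put
\begin{align*}
M(a,b)&=M_\psi(X,X^{+4\ell}),\\
W(a,b)&=S_\Omega(B|C)+S_\Omega(B|AE),\\
I(a,b)&=I_\Omega(A:C|B).
\end{align*}
The first quantity belongs to the original state. The other two belong to the softened strip.

\begin{lemma}\label{lem:compare}
$W(a,b)\le M(a,b)+I(a,b)+o(1)$.
\end{lemma}
\begin{proof}
Each region $Y$ occurring in $M$, $W$, $I$ or $I_\Omega(A:C)$ meets $\{y<2\ell\}$ in a set of the form $Y_0=J\times[0,2\ell)$. Apply Lemma \ref{lem:sandwich} to $S(Y\setminus Y_0|Y_0)$, with $\cG=\Gamma$ for $\psi$ and $\cG=G$ for $\Omega$. In both cases we obtain
\[
S(Y)=e(J)+\sum_{v:\,y_v\ge2\ell}s_v(Y)+o(1),\qquad e(J)=S_\psi(Y_0)-\sum_{v:\,y_v=2\ell}s_v(Y_0).
\]
The function $e$ is the same for the two states, up to $o(1)$. This is because $\Omega$ agrees with $\psi$ on $Y_0$, and $G$ agrees with $\Gamma$ near height $2\ell$, up to small errors.

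The vertex sums cancel in all four combinations. In $I(a,b)$ and $I_\Omega(A:C)$, no vertex touches both $A$ and $C$. In $W$, the terms cancel in pairs at a vertex not touching $B$. At a vertex touching $B$ with $y_v\ge2\ell$, all four tiles lie in $ABCE$, so $BC$ is complementary to $AE$ and $ABE$ to $C$. In $M$, the terms cancel at a vertex not touching $X$. At the other vertices $X^{+4\ell}$ is full, and the collar is complementary to $X$.

Denoting intervals by the names of the boxes above them, we have, up to $o(1)$,
\begin{align*}
W&=e(AB)+e(BC)-e(A)-e(C),\\
M&=e(B)+e(ABC)-e(AC),\\
I&=e(AB)+e(BC)-e(B)-e(ABC),\\
I_\Omega(A:C)&=e(A)+e(C)-e(AC).
\end{align*}
Thus $W=M+I-I_\Omega(A:C)+o(1)$, and $I_\Omega(A:C)\ge0$.
\end{proof}

\begin{proposition}\label{prop:one}
$\displaystyle M(a,b)\ge\frac{|\nu|}{12}\Big(\log\frac1{I(a,b)+L^{-2}}-6\log\ell\Big)-O(1)$.
\end{proposition}
\begin{proof}
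Write $I=I(a,b)$. Since $M\ge0$, we may assume that the bracket is positive. In particular $I\le1$. Choose $t$ with
\[
e^{2\pi|t|}=\ell^{-6}(I+L^{-2})^{-1},
\]
and with the sign that makes the main term in Proposition \ref{prop:pump} nonnegative. Note that $|t|\le\log L$.

Order the regions as $E,A,B,C$. Every subsystem used in Section \ref{sec:speed} is then a union of consecutive regions, so Proposition \ref{prop:speed} applies to $\Omega$. Take $\eta=L^{-2}$ there. Both $\log d_A$ and $\log(d_C/\eta)$ are $O(\ell^2)$, so $\theta=O(\ell^{-2})$ and $\theta\log d_A=O(1)$. Combining Propositions \ref{prop:pump} and \ref{prop:speed} with Lemma \ref{lem:compare},
\[
\frac{\pi|\nu|}6|t|\le W(a,b)+O(1)\le M(a,b)+O(1).\qedhere
\]
\end{proof}

\subsection{Averaging along the boundary}
\begin{theorem}\label{thm:mean}
Under \eqref{eq:scales}, and uniformly in $x_0$ and $L'\in[L/2,2L]$,
\[
\overline M:=\operatorname*{mean}_{x_0\le a<b\le x_0+L}M(a,b)\ \ge\ \frac{|\nu|}6\log L-c_0\log\ell
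\]
for large $L$, where $c_0$ depends only on $\nu$.
\end{theorem}
\begin{proof}
Take $x_0=0$ and put $w=4\ell$. We may assume $\overline M\le|\nu|\log L$. The state $\Omega$ does not depend on $a,b$. We claim that
\begin{equation}\label{eq:telescope}
\sum_{a'=a+w}^{b}\ \sum_{b'=b+w}^{L}I(a',b')\ \le\ w^2\,W(a,b).
\end{equation}
Fix the residues of $a'$ and $b'$ modulo $w$. The boxes $A$ belonging to the various $a'$ are then consecutive, and so are the boxes $C$ belonging to the various $b'$. By the chain rule, the sum telescopes to one conditional mutual information of three consecutive boxes. The left one lies in $B$, the middle one contains $C$, and the right one lies beyond $C$. By the chain rule and strong subadditivity this is at most $I_\Omega(B:D|C)$, where $D$ is a long box of height $5\ell$ immediately to the right of $C$. Weak monotonicity gives $S(B|CD)\ge-S(B|AE)$, so $I_\Omega(B:D|C)\le W(a,b)$. Summing over residues proves \eqref{eq:telescope}.

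Let $\mathcal P$ be the set of pairs $(a',b')$ for which $a'$ and $b'-a'$ are both at least $L/\log L$. It contains all but a fraction $O(1/\log L)$ of the pairs. Each of its members occurs on the left of \eqref{eq:telescope} for at least $L^2/(4\log^2L)$ choices of $(a,b)$. Since $I(a,b)\le2S_\Omega(A)=O(\ell^2)$, Lemma \ref{lem:compare} gives $W\le M+O(\ell^2)$. Summing \eqref{eq:telescope} over $(a,b)$, we obtain
\[
\operatorname*{mean}_{\mathcal P}I=O\Big(\frac{\ell^2\log^2L}{L^2}\,(\overline M+\ell^2)\Big)\le\frac{\ell^5}{L^2}.
\]
By Proposition \ref{prop:one} and Jensen's inequality, the mean of $M$ over $\mathcal P$ is at least $\frac{|\nu|}{12}(2\log L-12\log\ell)-O(1)$. The remaining pairs have $M\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $L'=L$. If $r\le4\ell$, monotonicity gives $2\cE_r(L)\ge\overline M$. For a general edge state, \eqref{eq:scales} holds with $\ell$ of order $L^\delta$, for any fixed $\delta\in(0,\frac12)$. Letting $\delta\to0$ gives the first assertion. For a ground state, Lemma \ref{lem:ground} allows $\ell_0=\lceil\log^3L\rceil$, which gives the second.
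\end{proof}

\section{Further generalisations}\label{sec:general}

\subsection{Corners, bumps and domain walls}
Suppose that the material occupies $\{y\ge f(x)\}$, with $f:\ZZ\to\ZZ$ Lipschitz. The shear $(x,y)\mapsto(x,y-f(x))$ takes it to $\HH$, and preserves the gap and the finite range of $h$. In the new coordinates, \eqref{eq:bec} is the conductance of a curved edge across a transversal line. By \cite[Theorem 1]{DZ} it still equals $\pm\nu/2\pi$. So Theorem \ref{thm:main} holds, with boxes that follow the boundary.

Every convex or concave sector has this form in a suitable basis of $\ZZ^2$, whether its slopes are rational or irrational. It suffices to choose the second basis vector pointing into the sector, with its negative pointing out. Imperfections within a bounded distance of the graph are handled by lowering $f$ and filling the missing sites with decoupled pure states. This covers the geometries of \cite{Thiang}.

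A domain wall between two bulks is reduced to an edge by folding. The coefficient is then $|\nu_+-\nu_-|/12$.

\subsection{Interacting bulks}
An automorphism $\alpha$ is \emph{locally generated} if it is the time-one flow of a time-dependent even interaction $\Phi_Z(t)$ with
\[
\sup_{t,z}\sum_{Z\ni z}(1+\operatorname{diam}Z)^m\|\Phi_Z(t)\|<\infty\qquad\text{for every }m.
\]
Such automorphisms relate the ground states within a gapped phase \cite{BMNS}. By the Lieb--Robinson bound \cite{NSY}, they move an observable $\cO\in\cA(X)$ to within $O(|X|r^{-m}\|\cO\|)$ of $\cA(X^{+r})$, for every $m$.

\begin{lemma}\label{lem:lga}
Let $X$ be a box with sides $O(L)$, and let $L^\delta\le w\le L$. For every even state $\varphi$,
\[
M_{\varphi\circ\alpha}(X,X^{+3w})\le M_\varphi(X^{+w},X^{+2w})+o(1).
\]
\end{lemma}
\begin{proof}
Delete the terms of $\Phi$ that cross the boundary of $X^{+w}$ or of $X^{+2w}$. The resulting automorphism $\alpha'$ preserves the algebras of $X^{+w}$ and $X^{+2w}\setminus X^{+w}$. The deleted terms have total norm $O(L^2)$. Hence $\alpha=\alpha'\circ\Ad u$, where $u$ is generated by these terms after transport by the two flows. By the Lieb--Robinson bound, $u$ is negligibly close to an even unitary in $\cA(X^{+3w}\setminus X)$. Such a unitary does not change $M(X,X^{+3w})$. By (E2) and monotonicity, up to $o(1)$,
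\[
M_{\varphi\circ\alpha}(X,X^{+3w})=M_{\varphi\circ\alpha'}(X,X^{+3w})\le M_{\varphi\circ\alpha'}(X^{+w},X^{+2w})=M_\varphi(X^{+w},X^{+2w}).\qedhere
\]
\end{proof}

\begin{theorem}
The first assertion of Theorem \ref{thm:main} holds whenever $\psi\circ\alpha$ is an edge state of $\omega$ for some locally generated $\alpha$.
\end{theorem}
\begin{proof}
Take $\ell$ of order $L^\delta$ and $w=\lfloor4\ell/3\rfloor$. Apply Theorem \ref{thm:mean} to $\psi\circ\alpha$, with boxes of height $L-w$, on the stretch shortened by $w$ at both ends. Lemma \ref{lem:lga} transfers the bound to $\psi$ and the boxes $X^{+w}$, with any collar $r\le w$. These are all but a fraction $o(1)$ of the boxes $X_{ab}$. Now let $\delta\to0$.
\end{proof}

\subsection{Free edges attain the bound}
\begin{proposition}\label{prop:sharp}
For every $k\ge1$ there are a Chern insulator with $|\nu|=2k$, a free half-plane ground state, and a choice of $r=L^{o(1)}$, such that $\cE_r(L)=(\frac k6+o(1))\log L$.
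\end{proposition}
\begin{proof}
By stacking we may take $k=1$. We use ordinary complex fermions, with the Bloch Hamiltonian
\[
\sin\kappa\,\sigma_x+\sin\kappa'\,\sigma_y+(1+\cos\kappa+\cos\kappa')\,\sigma_z .
\]
It has the gap $(-1,1)$ and Chern number $\pm1$. In this gap, its compression $H_0$ to $\HH$ has a single band $\pm\sin\kappa$, for $\frac\pi2<\kappa<\frac{3\pi}2$. The eigenvectors $u_\kappa$ are smooth in $\kappa$ and decay exponentially in $y$. Let $\psi_1$ fill the spectrum of $H_0$ below $\frac12$, and let $\psi_2$ fill the spectrum above $-\frac12$. Both are free ground states with $|\nu|=2$.

Take a smooth function $\phi$, equal to $0$ below $-\frac12$ and to $1$ above $\frac12$. Let the unitary $\exp(\frac{i\pi}2\phi(H_0)\otimes\sigma_x)$ act on the two layers of $\psi_1\otimes\psi_2$. In the resulting state the first layer is full. The second layer is empty except for the vectors $u_\kappa$ with $\kappa\in\mathcal K=[\frac{5\pi}6,\frac{7\pi}6]$.

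Add an empty layer, and let $e$ be one of its orbitals on the boundary row. Apply $\exp\big(\frac\pi2\chi(\kappa)(|e\rangle\langle u_\kappa|-|u_\kappa\rangle\langle e|)\big)$, where $\chi$ is smooth, equal to $1$ on $\mathcal K$, and supported in $(\frac\pi2,\frac{3\pi}2)$. Both unitaries are locally generated. The final state is a product state stacked with a single chain whose Fermi sea is $\mathcal K$. In that chain an interval of length $m$ has entropy $\frac13\log m+O(1)$ \cite{JK}.

By Lemma \ref{lem:lga} and $M(X,X^+)\le2S(X)$, the values of $\cE_r(L)$ for $\psi_1$ and $\psi_2$ sum to at most $\frac13\log L+O(1)$ when $r=\lceil L^\delta\rceil$. This remains true if $\delta$ tends to zero slowly enough. By Theorem \ref{thm:main}, each of the two values is at least $(\frac16-o(1))\log L$. So both equal $(\frac16+o(1))\log L$.
\end{proof}

\end{document}
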